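\documentclass[11pt]{article}

\usepackage{algorithmic, algorithm}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\xk}{x^{(k)}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\sign}{sign}

\title{On Learning Large Margin Halfspaces\\ Beyond the Kernel Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies agnostic learning of halfspaces with margin $\gamma$ under arbitrary distributions. Given labeled points in the unit ball, the objective is to produce a classifier whose error is at most $\alpha$ times the $\gamma$-margin error of the best halfspace, plus $\eps$. Support Vector Machines achieve $\alpha=O(1/\gamma)$. The known polynomial time algorithms improve on this by at most a polylogarithmic factor, and Daniely, Linial and Shalev-Shwartz proved that no efficient kernel method can do better.

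We show that this barrier does not hold for efficient algorithms in general. We give a polynomial time algorithm whose approximation ratio is
\[
\frac{1}{\gamma}\cdot 2^{-\Omega\left((\log\log(1/\gamma))^2\right)} .
\]
The factor saved exceeds every fixed power of $\log(1/\gamma)$. The same algorithm tolerates a higher rate of malicious noise than the algorithm of Long and Servedio, again by a superpolylogarithmic factor. Finally, its analysis gives a lower bound on the rigidity of margin complexity which holds for every Hadamard matrix.
\end{abstract}

\section{Introduction}

Learning a halfspace which separates the data with a large margin is among the oldest problems in machine learning. It underlies both the Perceptron~\cite{Rosenblatt} and Support Vector Machines (SVM)~\cite{CV}. In the separable case we are given points $x$ in the unit ball $\B\subset\R^d$ with labels $y\in\{1,-1\}$, and some $w\in\B$ satisfies $y\ip{w,x}>\gamma$ for all of them. Both algorithms then learn in time polynomial in $1/\gamma$, from a number of examples which does not depend on $d$.

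In the agnostic model~\cite{KSS} the examples come from an arbitrary distribution $\cP$ on $\B\times\{1,-1\}$. The learner is compared with the best {\it margin error}
\begin{equation}\label{eq:err}
\Err_\gamma(\cP)=\inf_{w\in\B}\ \Pr_{(x,y)\sim\cP}\big[\,y\ip{w,x}\le\gamma\,\big].
\end{equation}
An algorithm has {\it approximation ratio} $\alpha(\gamma)$ if for every $\cP$ and $\eps>0$ it outputs, with high probability, a classifier whose error is at most $\alpha(\gamma)\Err_\gamma(\cP)+\eps$. The classifier need not be a halfspace. The algorithm is {\it efficient} if it uses $\poly(1/\gamma,1/\eps)$ examples, and both it and its classifier run in time $\poly(d,1/\gamma,1/\eps)$.

SVM is efficient and has ratio $O(1/\gamma)$. Minimizing any other convex loss over linear functions does no better~\cite{BLSS,LS}. In~\cite{LS} Long and Servedio obtain the ratio $O\big(1/(\gamma\sqrt{\log(1/\gamma)})\big)$ by boosting, and Birnbaum and Shalev-Shwartz~\cite{BS} match it using a kernel. Smaller ratios are available at a higher cost. Ratio $1$ is achievable in time exponential in $\tilde O(1/\gamma)$~\cite{SSS}, and ratio $\alpha$ in time exponential in $\tilde O(1/(\alpha\gamma))$~\cite{BS}. Diakonikolas, Kane and Manurangsi~\cite{DKM} give a learner which outputs a halfspace, in time exponential in $\tilde O(1/(\alpha\gamma)^2)$. All of these running times are exponential in a power of the factor saved over $1/\gamma$. In polynomial time they therefore save at most a polylogarithmic factor.

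In~\cite{DLS} Daniely, Linial and Shalev-Shwartz show that for kernel methods this is unavoidable. Whatever the kernel and the convex loss, an efficient kernel based learner has ratio $\Omega\big(1/(\gamma\polylog(1/\gamma))\big)$. For general algorithms much less is ruled out. Daniely~\cite{Daniely} excludes the ratio $2^{\log^{1-\nu}(1/\gamma)}$, for every $\nu>0$, under an assumption on refuting random XOR formulas. This leaves open whether the bound of~\cite{DLS} is a limitation of kernels or of efficient computation. We show that it is a limitation of kernels.

Halfspaces in~\cite{DLS} may have an offset $b\in\R$, whereas those in~(\ref{eq:err}) pass through the origin. The difference is immaterial. For $\gamma<1$, truncating $b$ to $[-2,2]$ does not change the margin error. Mapping $x$ to $(x,1)/\sqrt2$ and $(w,b)$ to $(w,b)/\sqrt5$ then removes the offset and divides the margin by $\sqrt{10}$. We therefore work with~(\ref{eq:err}) throughout.

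\subsection{Results and techniques}

Our main result, Theorem~\ref{thm:main}, is an efficient algorithm with ratio $1/(K\gamma)$, where
\[
K=2^{\Omega\left((\log\log(1/\gamma))^2\right)}=\big(\log(1/\gamma)\big)^{\Omega(\log\log(1/\gamma))}.
\]
By smooth boosting, it suffices to find a function with correlation $\poly(\gamma)$ with the labels when the margin error is at most $K\gamma$. The obvious candidate is the linear function given by the vector $\E[yx]$. The correctly classified examples contribute about $\gamma$ or more to this vector in direction $w$, but the remaining examples can cancel their contribution.

In Section~\ref{sec:cover} we show that examples which can cause such a cancellation must be clustered. We sample $\poly(K)/\gamma$ landmarks and assign to each point a list of $\poly(K)$ landmarks which are close to it. Then some set $I$ of $\poly(K)$ landmarks meets the lists of nearly all the harmful examples, and the lists of few others. Discarding the examples whose lists meet $I$ would solve the problem. However, $I$ is unknown, and there are $(1/\gamma)^{\poly(K)}$ possibilities for it.

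Instead of guessing $I$ we would like to expand the event ``the list misses $I$'' by inclusion-exclusion, and argue that a single term correlates with the labels. This is useful only if lists meet $I$ in few elements. In Section~\ref{sec:thin}, which contains the main idea, we thin the lists without knowing $I$. The thinned lists of the harmful examples still meet a suitable enlargement of $I$. On the other hand, hardly any thinned list meets it in more than $(\log(1/\gamma))^{1/4+o(1)}$ elements.

In Section~\ref{sec:alg} we truncate the expansion at that level, which leaves at most $1/\gamma$ terms. This gives the weak learner, and boosting completes the algorithm. The lower bound of~\cite{DLS} does not apply because it concerns a feature map which is fixed in advance, while our features are built from the data. Appendices~\ref{app:noise} and~\ref{app:rigid} give the consequences for malicious noise and for margin complexity.

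Several ingredients have precedents. That harmful noise must be aligned, and shows up in second moments, is used by Klivans, Long and Servedio~\cite{KLS}; see also~\cite{DKM}. Our thinning merges dense neighborhoods and retires sparse ones over a sequence of growing scales, much like the spanner construction of Elkin and Peleg~\cite{EP}. The use of smooth boosting against noise is due to Servedio~\cite{Servedio}, and the weights we use go back to Impagliazzo~\cite{Impagliazzo}.

\section{Preliminaries and notations}

We write $\|\cdot\|$ for the $\ell_2$ norm of a vector and the operator norm of a matrix, and $[n]$ for $\{1,\ldots,n\}$. Logarithms are base $2$ and $\sign(0)=1$. Running times count arithmetic operations on real numbers.

The following parameters depend only on $\gamma$ and are used throughout:
\begin{align*}
T&=\big\lfloor\tfrac18\log\log(1/\gamma)\big\rfloor, & D&=4^T, & \Delta&=TD,\\
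a&=D^T=2^{2T^2}, & K&=a^{1/18}=2^{T^2/9}, & b_t&=a^{(\Delta+2)5^t}\quad(0\le t\le T).
\end{align*}
Here $a$ bounds the length of a list, $T$ is the number of thinning rounds, $D$ is the factor by which each round shrinks a list, and $\Delta$ is the level at which inclusion-exclusion is truncated. Note that $b_{t+1}=b_t^5$.

Our result is asymptotic and we do not optimize constants. We assume that $\gamma\le\gamma_0$, where $\gamma_0$ is an absolute constant small enough to ensure $T\ge10$. For larger margins one can run the algorithm with $\gamma_0$, since $\Err_{\gamma_0}\le\Err_\gamma$. As $T\ge10$ we have
\[
\log\big(b_T^{\Delta}\big)=2T^2\Delta(\Delta+2)5^T\le4T^4\,80^T\le256^T\le\log(1/\gamma).
\]
Consequently,
\begin{equation}\label{eq:params}
b_T^{\Delta}\le1/\gamma,\qquad K\ge2^{11},\qquad K\gamma\le a/b_T\le1/8.
\end{equation}

Until Section~\ref{sec:gen} we work with a fixed sample $(x^{(1)},y_1),\ldots,(x^{(m)},y_m)\in\B\times\{1,-1\}$. We denote by $\mu$ a probability distribution on this sample, which is known to the algorithm. The {\it mass} of a set of examples is its probability under $\mu$. The {\it correlation} of a function $h:\B\to[-1,1]$ is $\E_\mu[y\,h(x)]$.

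\begin{definition}[Good vector, balanced distribution]
A vector $w\in\B$ is good for $\mu$ if the examples with $y\ip{w,x}\le\gamma$ have mass at most $K\gamma$. The distribution $\mu$ is balanced if $\|\E_\mu[yx]\|\le\gamma$.
\end{definition}

\begin{definition}[Harmful examples]
Given a good vector $w$, an example $(x,y)$ is harmful if $y\ip{w,x}<-1/(8K)$.
\end{definition}

The harmful examples have mass at most $K\gamma$. The margin errors which are not harmful decrease $\E_\mu[y\ip{w,x}]$ by at most $\gamma/8$ altogether, so we will not need to locate them.

\section{Covering the harmful examples}\label{sec:cover}

In this section we assign a short list to every point of $\B$. Closeness is measured by an inner product in which the directions of large variance are shrunk. This makes every point close to only a small part of the distribution, while the harmful examples remain close to one another.

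\begin{algorithm}[ht]
\caption{Landmark Lists}\label{alg:lists}
\begin{algorithmic}
\STATE {\bf Input:} A distribution $\mu$ on the sample
\STATE {\bf Output:} A map $L$ from $\B$ to subsets of $[n]$ of size at most $a$
\STATE $s\leftarrow\lceil100/\gamma^2\rceil$, \ $n\leftarrow\lceil K^7/\gamma\rceil$
\STATE Draw $s+n$ independent examples from $\mu$, and call their points $u_1,\ldots,u_s,z_1,\ldots,z_n$
\STATE $\hat\Sigma\leftarrow\frac1s\sum_{j=1}^su_ju_j^\top$, \ $Q\leftarrow(\Id+\hat\Sigma/\gamma)^{-1}$
\STATE Write $x\sim z$ if $|x^\top Qz|\ge K^{-4}$
\STATE {\bf return:} $L(x)=\{i: x\sim z_i\}$ if this set has at most $a$ elements, and $L(x)=\emptyset$ otherwise
\end{algorithmic}
\end{algorithm}

For the rest of this section we assume that $\mu$ is balanced and that $w$ is good for $\mu$. Since $0\prec Q\preceq\Id$, we have $|x^\top Qz|\le1$ for all $x,z\in\B$.

\begin{claim}\label{claim:Q}
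With probability at least $0.99$ over $u_1,\ldots,u_s$, both of the following hold.
\begin{enumerate}
\item For every $z\in\B$, the examples with $x\sim z$ have mass at most $K^8\gamma$.
\item For every $v\in\R^d$, $\ip{w,v}^2\le4K\,v^\top Qv$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\Sigma=\E_\mu[xx^\top]$. Each matrix $u_ju_j^\top$ has Frobenius norm at most $1$, so the expected squared Frobenius norm of $\hat\Sigma-\Sigma$ is at most $1/s\le\gamma^2/100$. By Markov's inequality, $\|\hat\Sigma-\Sigma\|\le\gamma$ with probability at least $0.99$. Suppose that this holds. Then $\Sigma\preceq\gamma\,\Id+\hat\Sigma=\gamma Q^{-1}$, and hence
\[
\E_\mu\big[(x^\top Qz)^2\big]=z^\top Q\Sigma Qz\le\gamma\,z^\top Qz\le\gamma .
\]
The first part follows by Markov's inequality.

For the second part let $g=y\ip{w,x}\in[-1,1]$. Since $\mu$ is balanced, $\E_\mu[g]\le\gamma$. Since $w$ is good, $\E_\mu[\max(-g,0)]\le K\gamma$. Therefore
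\[
w^\top\Sigma w=\E_\mu[g^2]\le\E_\mu|g|=\E_\mu[g]+2\,\E_\mu[\max(-g,0)]\le(2K+1)\gamma .
\]
It follows that $w^\top Q^{-1}w=\|w\|^2+w^\top\hat\Sigma w/\gamma\le2K+3\le4K$. By Cauchy-Schwarz, $\ip{w,v}^2\le(w^\top Q^{-1}w)(v^\top Qv)$.
\end{proof}

Call a harmful example $(x,y)$ {\it isolated} if the harmful examples $(x',y')$ with $x'\sim x$ have mass less than $K^{-5}\gamma$.

\begin{claim}\label{claim:isolated}
If $Q$ satisfies the conclusions of Claim~\ref{claim:Q}, then the isolated examples have mass at most $\gamma/K$.
\end{claim}

\begin{proof}
Suppose that their mass is $p>0$. Draw $(x,y)$ and $(x',y')$ independently from $\mu$ conditioned on being isolated, and let $v=\E[yx]$. Isolated examples are harmful, so $\ip{w,v}\le-1/(8K)$. By Claim~\ref{claim:Q} and~(\ref{eq:params}),
\[
2K^{-4}\le\frac1{256K^3}\le v^\top Qv=\E\big[yy'\,x^\top Qx'\big]\le\Pr[x\sim x']+K^{-4}.
\]
Thus $\Pr[x\sim x']\ge K^{-4}$. On the other hand, the definition of an isolated example gives $\Pr[x\sim x']\le K^{-5}\gamma/p$. Hence $p\le\gamma/K$.
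\end{proof}

\begin{lemma}\label{lem:cover}
Let $\mu$ be balanced and let $w$ be good for $\mu$. With probability at least $1/2$, the output of Algorithm~\ref{alg:lists} has the following properties.
\begin{enumerate}
\item For every $i\in[n]$, $\Pr_\mu[i\in L(x)]\le a\gamma$.
\item There is a set $I\subseteq[n]$ with $|I|\le a$ such that the harmful examples with $L(x)\cap I=\emptyset$ have mass at most $\gamma/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a matrix $Q$ satisfying the conclusions of Claim~\ref{claim:Q}. The first property holds because $K^8\le a$. The landmarks $z_i$ are independent of $Q$, and $n\le2K^7/\gamma$. Let $I$ be the set of indices $i$ for which $z_i$ came from a harmful example. Then $\E|I|\le nK\gamma\le2K^8$, so $|I|>a=K^{18}$ with probability at most $2K^{-10}$.

Consider a harmful example $(x,y)$ which is not isolated. Its list can miss $I$ for two reasons. The first is that no $i\in I$ satisfies $x\sim z_i$. This has probability at most
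\[
(1-K^{-5}\gamma)^n\le e^{-K^2}\le K^{-2}.
\]
The second is that more than $a$ landmarks satisfy $x\sim z_i$. By Claim~\ref{claim:Q} and the symmetry of $\sim$, their expected number is at most $nK^8\gamma\le2K^{15}$. So this has probability at most $2K^{-3}\le K^{-2}$.

Together with Claim~\ref{claim:isolated}, the expected mass of the harmful examples whose lists miss $I$ is at most $\gamma/K+2K^{-2}\cdot K\gamma=3\gamma/K$. It exceeds $\gamma/8$ with probability at most $24/K$. The total failure probability is at most $0.01+2K^{-10}+24/K<1/2$.
\end{proof}

\section{Thinning the lists}\label{sec:thin}

A list may meet the set $I$ of Lemma~\ref{lem:cover} in anywhere between $0$ and $a$ elements. We now reduce this range. Call two landmarks adjacent if they often appear in the same list. Since $I$ is small, the elements in which a list meets $I$ are almost always pairwise adjacent. Hence, a list in which every element has few neighbors meets $I$ in few elements.

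If an element does have many neighbors in the list, we let it represent all of them. This shortens the list, but $I$ must now be enlarged by its neighbors. The larger set calls for a weaker notion of adjacency, and we repeat. Formally, for $0\le t<T$ let $H_t$ be the graph on $[n]$ in which distinct $i$ and $j$ are adjacent if
\begin{equation}\label{eq:graphs}
\Pr_\mu\big[\{i,j\}\subseteq L(x)\big]\ge a\gamma/b_t^3 .
\end{equation}
These graphs are computed from $\mu$ and $L$ alone.

\begin{algorithm}[ht]
\caption{Thinning}\label{alg:thin}
\begin{algorithmic}
\STATE {\bf Input:} A list $L(x)\subseteq[n]$ of size at most $a$, and graphs $H_0,\ldots,H_{T-1}$ on $[n]$
\STATE {\bf Output:} A list $L^*(x)\subseteq[n]\times\{0,\ldots,T-1\}$
\STATE $L_0\leftarrow L(x)$
\FOR{$t=0,\ldots,T-1$}
  \STATE $R_t\leftarrow L_t$, \ $L_{t+1}\leftarrow\emptyset$
  \WHILE{some $i\in R_t$ has at least $D$ $H_t$-neighbors in $R_t$}
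    \STATE Add the smallest such $i$ to $L_{t+1}$
    \STATE Remove $i$ and all of its $H_t$-neighbors from $R_t$
  \ENDWHILE
\ENDFOR
\STATE {\bf return:} $L^*(x)=\{(i,t): 0\le t<T,\ i\in R_t\}$
\end{algorithmic}
\end{algorithm}

Below, $L_t$ and $R_t$ denote the final values of these sets.

\begin{claim}\label{claim:empty}
In Algorithm~\ref{alg:thin} we have $L_T=\emptyset$ and $|L^*(x)|\le a$.
\end{claim}

\begin{proof}
Whenever an element is added to $L_{t+1}$, at least $D+1$ elements leave $R_t$. Thus $|L_{t+1}|\le|L_t|/(D+1)$, and $|L_T|\le D^T/(D+1)^T<1$. Moreover, $L_{t+1}\subseteq L_t$ and $R_t\subseteq L_t\setminus L_{t+1}$. So the sets $R_t$ are disjoint subsets of $L(x)$.
\end{proof}

\begin{lemma}\label{lem:thin}
Suppose that $|L(x)|\le a$ for all $x$, and that $\Pr_\mu[i\in L(x)]\le a\gamma$ for all $i$. Let $L^*$ be obtained from Algorithm~\ref{alg:thin} with the graphs~(\ref{eq:graphs}). Then for every $I\subseteq[n]$ with $|I|\le a$ there is a set $I^*$ with $|I^*|<b_T$ such that $N(x)=|L^*(x)\cap I^*|$ satisfies the following.
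\begin{enumerate}
\item If $L(x)\cap I\ne\emptyset$ then $N(x)\ge1$.
\item $\Pr_\mu[N(x)\ge1]\le1/8$.
\item $\Pr_\mu[N(x)>\Delta]\le2\gamma/a^{\Delta+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $i\in[n]$,
\[
\sum_{j}\Pr_\mu\big[\{i,j\}\subseteq L(x)\big]\le a\Pr_\mu[i\in L(x)]\le a^2\gamma .
\]
Hence every vertex of $H_t$ has degree at most $ab_t^3$. Let $I_0=I$, and let $I_{t+1}$ consist of $I_t$ together with all of its $H_t$-neighbors. We have $|I_0|\le b_0$, and $b_t(1+ab_t^3)\le b_t^5=b_{t+1}$ since $b_t\ge2a$. By induction, $|I_t|\le b_t$ for all $t\le T$. Define
\[
I^*=\{(i,t):0\le t<T,\ i\in I_t\}.
\]
Then $|I^*|\le Tb_{T-1}<b_T$ and $N(x)=\sum_{t<T}|R_t\cap I_t|$.

For the first part, suppose that $L_0\cap I_0\ne\emptyset$. Let $t$ be the largest index with $L_t\cap I_t\ne\emptyset$, and take $j\in L_t\cap I_t$. By Claim~\ref{claim:empty}, $t<T$. If $j$ had been removed from $R_t$, it would be equal or $H_t$-adjacent to some $i\in L_{t+1}$. That $i$ would lie in $I_{t+1}$, contradicting the choice of $t$. So $j\in R_t\cap I_t$ and $N(x)\ge1$.

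For the second part, $N(x)\ge1$ implies that $L(x)$ meets $I_{T-1}$. By the union bound and~(\ref{eq:params}), the probability of this is at most $b_{T-1}a\gamma\le b_{T-1}^2/b_T\le1/8$.

For the third part, call $x$ {\it exceptional} if for some $t<T$ the list $L(x)$ contains two elements of $I_t$ which are not adjacent in $H_t$. There are fewer than $b_t^2$ such pairs in $I_t$. By~(\ref{eq:graphs}), the exceptional points have mass at most
\[
\sum_{t<T}b_t^2\cdot\frac{a\gamma}{b_t^3}\le\frac{2a\gamma}{b_0}=\frac{2\gamma}{a^{\Delta+1}} .
\]
If $x$ is not exceptional, then $R_t\cap I_t$ is a clique of $H_t$ for every $t<T$. When the inner loop ends, each element of $R_t$ has at most $D-1$ neighbors in $R_t$. Thus $|R_t\cap I_t|\le D$, and $N(x)\le TD=\Delta$.
\end{proof}

\section{Approximation algorithm}\label{sec:alg}

\subsection{A weak learner}

For a set $J\subseteq[n]\times\{0,\ldots,T-1\}$, let $\chi_J(x)$ equal $1$ if $J\subseteq L^*(x)$ and $0$ otherwise, and let
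\[
v_J=\E_\mu[\chi_J(x)\,yx].
\]
The noise can make $v_\emptyset=\E_\mu[yx]$ vanish. We show that it cannot make all of these vectors small at once.

\begin{lemma}\label{lem:vJ}
Suppose that some $w$ is good for $\mu$. With probability at least $1/2$ over Algorithm~\ref{alg:lists}, there is a set $J$ with $|J|\le\Delta$ and $\|v_J\|\ge\gamma^2/4$.
\end{lemma}

\begin{proof}
If $\mu$ is not balanced, take $J=\emptyset$. Otherwise, assume that the conclusions of Lemma~\ref{lem:cover} hold with the set $I$. Let $I^*$ and $N$ be given by Lemma~\ref{lem:thin}, and define
\[
W(x)=\sum_{J\subseteq I^*,\ |J|\le\Delta}(-1)^{|J|}\chi_J(x)=\sum_{j=0}^{\Delta}(-1)^j\binom{N(x)}{j}.
\]
If $N(x)=0$ then $W(x)=1$. If $1\le N(x)\le\Delta$ then $W(x)=(1-1)^{N(x)}=0$. In all cases $N(x)\le a$, so $|W(x)|\le\sum_{j\le\Delta}a^j\le2a^\Delta$.

Write $g=y\ip{w,x}$. We bound $\E_\mu[Wg]$ by splitting the examples with $W\ne0$ into four groups.
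\begin{itemize}
\item $N=0$ and $g>\gamma$. These have mass at least $1-1/8-K\gamma\ge3/4$, and contribute at least $3\gamma/4$.
\item $N=0$ and $-1/(8K)\le g\le\gamma$. These have mass at most $K\gamma$, and contribute at least $-\gamma/8$.
\item $N=0$ and $g<-1/(8K)$. These are harmful examples whose lists $L(x)$ miss $I$. They have mass at most $\gamma/8$, and contribute at least $-\gamma/8$.
\item $N>\Delta$. These contribute at least $-2a^\Delta\cdot2\gamma/a^{\Delta+1}=-4\gamma/a\ge-\gamma/4$.
\end{itemize}
Summing,
\[
\sum_{J\subseteq I^*,\ |J|\le\Delta}(-1)^{|J|}\ip{w,v_J}=\E_\mu[Wg]\ge\gamma/4 .
\]
By~(\ref{eq:params}) the number of terms is at most $(|I^*|+1)^\Delta\le b_T^\Delta\le1/\gamma$. One of them therefore satisfies $\|v_J\|\ge|\ip{w,v_J}|\ge\gamma^2/4$.
\end{proof}

The weak learner is now simple. It runs Algorithm~\ref{alg:lists}, computes the graphs~(\ref{eq:graphs}), and thins the lists of all the sample points. It then considers the functions
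\[
h_{J,k}(x)=\chi_J(x)\,y_k\ip{\xk,x}\in[-1,1],
\]
where $k\in[m]$ and $J$ is a set of size at most $\Delta$ which is contained in the thinned list of some sample point. It returns the one with the largest correlation. There are at most $m(a+1)^\Delta\le m/\gamma$ such sets $J$, so the running time is $\poly(m,d,1/\gamma)$. Note that $w$, $I$ and $I^*$ appear only in the analysis.

\begin{lemma}\label{lem:weak}
If some $w$ is good for $\mu$, then with probability at least $1/2$ the weak learner returns a function whose correlation is at least $\beta=\gamma^4/16$.
\end{lemma}

\begin{proof}
Take $J$ from Lemma~\ref{lem:vJ}. Since $v_J\ne0$, this set is contained in the thinned list of some sample point. The correlation of $h_{J,k}$ is $\ip{y_k\xk,v_J}$. Writing $\mu_k$ for the mass of the $k$'th example,
\[
\sum_{k=1}^m\mu_k\,\chi_J(\xk)\,\ip{y_k\xk,v_J}=\|v_J\|^2\ge\beta .
\]
The coefficients $\mu_k\chi_J(\xk)$ are nonnegative and their sum is at most $1$. Hence some $h_{J,k}$ has correlation at least $\beta$.
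\end{proof}

\subsection{Boosting}

We repeatedly reweight the sample in favor of the examples on which the current classifier does badly. No weight ever exceeds $1$. This limits the mass that the margin errors can acquire.

\begin{algorithm}[ht]
\caption{Approximate Margin Learning}\label{alg:boost}
\begin{algorithmic}
\STATE {\bf Input:} Examples $(x^{(1)},y_1),\ldots,(x^{(m)},y_m)$, a margin $\gamma\le\gamma_0$, and $\eps,\delta\in(0,1)$
\STATE {\bf Output:} A classifier on $\B$
\STATE $F\leftarrow0$, \ $M\leftarrow\lceil(\beta\eps)^{-2}\rceil$
\LOOP
  \STATE $\omega_k\leftarrow\min\big(1,\max(0,1-y_kF(\xk))\big)$ for all $k\in[m]$, \ $\bar\omega\leftarrow\frac1m\sum_k\omega_k$
  \STATE If $\bar\omega\le\eps$, {\bf return} $\sign(F)$
  \STATE Run the weak learner $\lceil\log((M+1)/\delta)\rceil$ times on the distribution $\mu_k=\omega_k/(m\bar\omega)$
  \STATE If no run achieves correlation at least $\beta$, {\bf return} $\sign(F)$
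  \STATE $F\leftarrow F+\beta\eps\,h$, where $h$ is the function of largest correlation found
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{claim}\label{claim:rounds}
Algorithm~\ref{alg:boost} updates $F$ at most $M$ times.
\end{claim}

\begin{proof}
Let $\varphi(u)=\int_u^\infty\min(1,\max(0,1-r))\,dr$ and $\Phi=\frac1m\sum_k\varphi(y_kF(\xk))$. Then $\Phi\ge0$, and initially $\Phi=1/2$. The derivative of $\varphi$ is $1$-Lipschitz and equals $-\omega_k$ at $y_kF(\xk)$. Since $|h|\le1$ and $\bar\omega>\eps$, an update changes $\Phi$ by at most
\[
-\beta\eps\,\bar\omega\,\E_\mu[y\,h(x)]+(\beta\eps)^2/2\le-(\beta\eps)^2/2 . \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:train}
Suppose that some $w\in\B$ satisfies $y_k\ip{w,\xk}\le\gamma$ for at most $\eta m$ indices $k$. Then, with probability at least $1-\delta$, the output of Algorithm~\ref{alg:boost} errs on at most a $\max\big(\eps,\eta/(K\gamma)\big)$ fraction of the sample.
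\end{lemma}

\begin{proof}
A misclassified example has weight $1$, so the fraction of errors is at most the final value of $\bar\omega$. Consider an iteration in which $\bar\omega>\max(\eps,\eta/(K\gamma))$. The margin errors of $w$ have mass at most $\eta/\bar\omega\le K\gamma$, so $w$ is good for $\mu$. By Lemma~\ref{lem:weak}, the algorithm stops in this iteration with probability at most $\delta/(M+1)$. By Claim~\ref{claim:rounds} there are at most $M+1$ iterations, and the union bound applies.
\end{proof}

\subsection{From the sample to the distribution}\label{sec:gen}

It remains to show that the classifier generalizes. We use the following standard sample compression bound~\cite{LW}. Its proof is included in Appendix~\ref{app:compress}.

\begin{lemma}\label{lem:compress}
Fix a rule which builds a classifier from a sequence of $q$ examples and $q'$ bits. Let $\eps\in(0,1)$ and draw $m\ge2q/\eps$ independent examples from $\cP$. With probability at least $1-m^q2^{q'}e^{-\eps^2m}$, every classifier which the rule builds from examples in the sample has error under $\cP$ at most $2\eps$ larger than its error on the sample.
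\end{lemma}

\begin{theorem}\label{thm:main}
Let $\gamma\le\gamma_0$ and $\eps,\delta\in(0,1)$. There is an algorithm which, for every distribution $\cP$ on $\B\times\{1,-1\}$, draws $\poly(1/\gamma,1/\eps,\log(1/\delta))$ examples and with probability at least $1-\delta$ outputs a classifier $f$ such that
\[
\Pr_{(x,y)\sim\cP}[f(x)\ne y]\le\frac{\Err_\gamma(\cP)}{K\gamma}+\eps,\qquad\text{where }K=2^{\Omega\left((\log\log(1/\gamma))^2\right)}.
\]
Both the algorithm and $f$ run in time $\poly(d,1/\gamma,1/\eps,\log(1/\delta))$.
\end{theorem}

\begin{proof}
We run Algorithm~\ref{alg:boost} on $m$ examples. A function $h_{J,k}$ is determined by the $s+n$ examples drawn in Algorithm~\ref{alg:lists}, the example $(\xk,y_k)$, the graphs $H_t$ and the set $J$. The graphs take at most $Tn^2$ bits and $J$ takes $Tn$ bits. We use one more bit for each of the $M$ possible updates to record whether it took place. The output is thus built by a fixed rule from
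\[
q=M(s+n+1)\ \text{ examples}\qquad\text{and}\qquad q'=M(Tn^2+Tn+1)\ \text{ bits}.
\]
Both numbers are $\poly(1/\gamma,1/\eps)$, and neither depends on $m$ or $d$. Hence we can choose $m=\poly(1/\gamma,1/\eps,\log(1/\delta))$ such that
\[
m\ge2q/\eps,\qquad m^q2^{q'}e^{-\eps^2m}\le\delta,\qquad e^{-2(\eps\gamma)^2m}\le\delta .
\]

Fix $w\in\B$ whose margin error under $\cP$ is at most $\Err_\gamma(\cP)+\eps\gamma$. By Hoeffding's inequality, with probability at least $1-\delta$ its margin error on the sample is at most $\Err_\gamma(\cP)+2\eps\gamma$. By Lemmas~\ref{lem:train} and~\ref{lem:compress}, with probability at least $1-3\delta$ the error of the output under $\cP$ is at most
\[
\eps+\frac{\Err_\gamma(\cP)+2\eps\gamma}{K\gamma}+2\eps\le\frac{\Err_\gamma(\cP)}{K\gamma}+4\eps .
\]
Replacing $\eps$ by $\eps/4$ and $\delta$ by $\delta/3$ gives the stated guarantee. The algorithm makes polynomially many calls to the weak learner. Evaluating the output at a new point requires computing and thinning at most $M$ lists.
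\end{proof}

\section{Discussion}

Theorem~\ref{thm:main} shows that efficient algorithms can beat every efficient kernel based learner in the sense of~\cite{DLS}. It does not determine the best efficient ratio. The factor $K$ is $(1/\gamma)^{o(1)}$, and we do not know whether a ratio of $(1/\gamma)^{1-c}$ is achievable for some constant $c>0$. The obstacle in our proof is Lemma~\ref{lem:thin}. Each round multiplies the bound on $\log|I_t|$ by a constant, so only $O(\log\log(1/\gamma))$ rounds are available, and each round shortens a list by only a power of $\log(1/\gamma)$. A thinning procedure in which $\log|I_t|$ grows additively would give a much larger saving. It would also be interesting to know whether the ratio obtained here is achievable by a learner which outputs a halfspace.

\appendix

\section{Proof of Lemma~\ref{lem:compress}}\label{app:compress}

\begin{proof}
Fix a sequence of $q$ indices in $[m]$ and a string of $q'$ bits. Conditioned on the examples at these indices, the classifier is fixed, and the other $m'\ge m-q\ge m/2$ examples are independent draws from $\cP$. Let $e'$ be the fraction of those examples which it misclassifies. By Hoeffding's inequality, its error under $\cP$ exceeds $e'+\eps$ with probability at most $\exp(-2\eps^2m')\le\exp(-\eps^2m)$. Its error on the whole sample is at least $e'm'/m\ge e'-q/m\ge e'-\eps$. The lemma follows by a union bound over the $m^q2^{q'}$ choices.
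\end{proof}

\section{A note on malicious noise}\label{app:noise}

Suppose that the examples are separable with margin $\gamma$, but that an $\eta$ fraction of them is replaced by an adversary. Servedio~\cite{Servedio} achieves error $\eps$ in polynomial time at a noise rate of order $\eps\gamma$. Long and Servedio~\cite{LS} raise this to order $\eps\gamma\sqrt{\log(1/\gamma)}$. Our algorithm tolerates a rate of order $\eps\gamma K$. This holds even in the nasty noise model~\cite{BEK}, where the adversary sees the entire sample before choosing which examples to replace.

\begin{theorem}
Let $\gamma\le\gamma_0$, and suppose that some $w\in\B$ satisfies $y\ip{w,x}>\gamma$ with probability $1$ under $\cP$. An adversary inspects $m$ independent examples from $\cP$ and replaces at most $\eta m$ of them by arbitrary elements of $\B\times\{1,-1\}$. For a suitable $m=\poly(d,1/\gamma,1/\eps,\log(1/\delta))$, there is a polynomial time algorithm which with probability at least $1-\delta$ outputs a classifier whose error under $\cP$ is at most $3\eta/(K\gamma)+\eps$.
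\end{theorem}

\begin{proof}
Let $\pi(x)$ be obtained by rounding each coordinate of $x$ toward zero to a multiple of $\gamma/(2d)$. Then $\pi(x)\in\B$ and $\|\pi(x)-x\|\le\gamma/2$. Run Algorithm~\ref{alg:boost} with margin $\gamma/2$ on the rounded sample, and output $x\mapsto\sign(F(\pi(x)))$.

Every example which was not replaced satisfies $y\ip{w,\pi(x)}>\gamma/2$, and halving the margin does not decrease $K$. By Lemma~\ref{lem:train}, with probability at least $1-\delta$ the error on the corrupted sample is at most $\eps+2\eta/(K\gamma)$. The error on the original sample is larger by at most $\eta\le\eta/(K\gamma)$.

A rounded example is described by $O(d\log(d/\gamma))$ bits. By the description in the proof of Theorem~\ref{thm:main}, the output therefore belongs to a fixed class of $2^{\poly(d,1/\gamma,1/\eps)}$ classifiers. By Hoeffding's inequality and the union bound, with probability at least $1-\delta$ every member of this class has error under $\cP$ within $\eps$ of its error on the original sample. Halving $\eps$ and $\delta$ gives the theorem.
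\end{proof}

\section{A note on the rigidity of margin complexity}\label{app:rigid}

Say that a sign matrix $A'$ has margin $\gamma$ if there are vectors $w_i,x_k$ of norm at most $1$ with $A'_{ik}\ip{w_i,x_k}>\gamma$ for all $i,k$. Linial and Shraibman~\cite{LinShr} study how many entries of a given matrix must be changed for it to have margin $\gamma$. For an $m\times m$ Hadamard matrix and $1/\gamma\ll\sqrt m$, the discrepancy method gives $\Omega(\gamma m^2)$. For the Walsh--Hadamard matrix it was recently shown that a third of the entries must change when $\log(1/\gamma)$ is below a constant times $(\log m)^{1/4}$~\cite{IP}. Since Algorithms~\ref{alg:lists} and~\ref{alg:thin} ignore the labels, we obtain a bound for all Hadamard matrices and for polynomially small margins.

\begin{theorem}
Let $\gamma\le\gamma_0$, and let $A$ be an $m\times m$ Hadamard matrix with $m>64/\gamma^5$. Every sign matrix with margin $\gamma$ differs from $A$ in more than $K\gamma m^2/2$ entries.
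\end{theorem}

\begin{proof}
Suppose not, and let $w_i,x_k$ be the corresponding vectors. Let $\mu^{(i)}$ be the uniform distribution on the examples $(x_k,A_{ik})$, $k\in[m]$. For at least half of the rows $i$, the vector $w_i$ is good for $\mu^{(i)}$. These distributions differ only in their labels, so one run of Algorithms~\ref{alg:lists} and~\ref{alg:thin} serves all of them. Let
\[
v_J^{(i)}=\frac1m\sum_{k=1}^mA_{ik}\,\chi_J(x_k)\,x_k .
\]
By Lemma~\ref{lem:vJ} and averaging, there is a run in which at least $m/4$ rows have $\|v^{(i)}_J\|\ge\gamma^2/4$ for some $J$ with $|J|\le\Delta$. The columns of $A$ are orthogonal, and each thinned list has at most $(a+1)^\Delta\le1/\gamma$ subsets of size at most $\Delta$. Hence
\[
\frac m4\cdot\frac{\gamma^4}{16}\le\sum_{|J|\le\Delta}\ \sum_{i=1}^m\big\|v_J^{(i)}\big\|^2=\sum_{|J|\le\Delta}\frac1m\sum_{k=1}^m\chi_J(x_k)\|x_k\|^2\le\frac1\gamma .
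\]
This contradicts $m>64/\gamma^5$.
\end{proof}

\end{document}
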